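\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}
\theoremstyle{plain}
\newtheorem{Claim}{Claim}
\newtheorem*{theo}{Theorem}
\newtheorem*{cor}{Corollary}

\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\td}{trdeg}
\DeclareMathOperator{\Fr}{Fr}
\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\inv}{^{-1}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Automorphism groups of algebraically closed fields]
{Can an algebraically closed field be recovered\\ from its automorphism group?}
\author{Claude}
\date{Autonomous unpublished manuscript}

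\begin{abstract}
Let $K$ be an algebraically closed field of infinite transcendence degree.
We show in ZFC that every isomorphism from $\Aut(K)$ onto the automorphism
group of another such field is induced by an isomorphism of the fields.
In particular, the group $\Aut(\C)$ is complete, a statement that Evans and
Lascar obtained from the continuum hypothesis.
\end{abstract}

\maketitle

\section*{Introduction}

Evans and Lascar showed in 1997, with the help of the continuum hypothesis,
that the automorphism group of the field of complex numbers is
\emph{complete}: its centre is trivial and all its automorphisms are inner
\cite{EL}. Here $\Aut(\C)$ is an abstract group, and its automorphisms are
not assumed continuous in any sense. The set-theoretic assumption serves to
recognize the pointwise stabilizers of small subfields among all subgroups.

One is left with the problem of whether the completeness of $\Aut(\C)$ is a
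theorem of ZFC. More generally, let $K$ be an algebraically closed field of
an arbitrary infinite transcendence degree $\kappa$. Does the abstract group
$\Aut(K)$ determine the field $K$ together with its action on $K$?

The usual tool is the \emph{small index property}. It says that a subgroup
of index at most $\kappa$ contains the pointwise stabilizer of an
algebraically closed subfield of transcendence degree less than $\kappa$.
Lascar \cite{La} proved it for $\kappa=\aleph_0$, and Lascar and Shelah
\cite{LS} for uncountable $\kappa$ with $\kappa^{<\kappa}=\kappa$. This
equality fails at every singular cardinal, and for $\kappa=2^{\aleph_0}$ it
is independent of ZFC. Melles and Shelah \cite{MS} dispensed with it for
saturated models of unsuperstable theories, but algebraically closed fields
are superstable. We know of no earlier unconditional solution of the problem.

We answer both questions affirmatively. Suppose that algebraically closed
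fields $K,K'$, of any characteristics, have infinite transcendence degree
over countable subfields $F,F'$. Our main result, Theorem \ref{Main}, states
that \emph{every group isomorphism $\Aut(K/F)\to\Aut(K'/F')$ is the
conjugation by a field isomorphism $K\to K'$.} Along the way we prove the
small index property for every infinite $\kappa$, regular or singular
(Theorem \ref{SIP}).

There is a parallel with Tolstykh's study \cite{To} of the automorphism group of a
free abelian group of infinite rank. He attaches direct summands of rank one
to a distinguished conjugacy class of involutions, and so reconstructs a
geometry inside the group. He then captures a large subgroup by means of
factorizations of bounded length. For algebraically closed $k$ the group
$\Aut(K/k)$ has no involutions. In Section 1 we
attach to an algebraically closed subfield $L$ the tuples of automorphisms
that freely permute a transcendence basis over $L$. These tuples form one
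conjugacy class in $\Aut(K/L)$. A bounded factorization is supplied by
Lemma \ref{Twist}: for each $g\in\Aut(K/L)$ there is such a tuple, of length
$\kappa$, which stays in the class when any of its entries are multiplied by
$g$. As in \cite{To}, this yields a first-order interpretation of the geometry
in the group, though here with parameters. It also yields the small index
property.

In Section 2 we show that isomorphisms respect the geometry. Applying the
small index property to an isomorphism, to its inverse, and then to a
subfield, we descend from small subfields to subfields of finite
transcendence degree. The field is then recovered from the geometry by a
theorem of Evans and Hrushovski \cite{EH}, as it is in \cite{EL}.

Several other ideas are borrowed. Producing many cosets from many conjugate
tuples goes back to Hodges, Hodkinson, Lascar and Shelah \cite{HHLS} and to
\cite{LS}. The use of a product of symmetric groups and of an almost disjoint
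family follows Dixon, Neumann and Thomas \cite{DNT}. Lemmas \ref{Gen} and
\ref{Least} are versions of standard facts (compare \cite{La,EL}), and we
prove them in the form needed.

\section{Free tuples of automorphisms}

In this section $k\subset K$ are algebraically closed fields, the degree
$\kappa=\td(K/k)$ is infinite, and $G=\Aut(K/k)$. The cardinality of $k$ is
arbitrary. A \emph{closed} subfield is an algebraically closed subfield $A$ of
$K$ containing $k$. Its \emph{dimension} is $\td(A/k)$, its
\emph{codimension} is $\td(K/A)$, and $G_A=\Aut(K/A)$. The fixed field of
$G_A$ is $A$. We write $\acl(S)$ for the least closed subfield containing $S$.
Fields that are algebraically disjoint over $C$ are called \emph{independent}
over $C$. We use the following facts of field theory freely
\cite[Chapter VIII]{Lang}.

\begin{itemize}
\item[(a)] An isomorphism between two subfields of $K$ extends to their
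algebraic closures. It extends to an automorphism of $K$ if $K$ has the same
transcendence degree over both.
\item[(b)] Closed subfields $A,B$ independent over a closed subfield
$C\subseteq A\cap B$ are linearly disjoint over $C$. Hence, if $A',B',C'$ is
another such triple, isomorphisms $A\to A'$ and $B\to B'$ that restrict to the
same isomorphism $C\to C'$ have a common extension $AB\to A'B'$.
\end{itemize}

\begin{Lem}\label{Gen}
Let closed subfields $A,B$ be independent over a closed subfield
$C\subseteq A\cap B$, and let $\td(K/AB)=\kappa$. Then $G_A$ and $G_B$
generate $G_C$.
\end{Lem}

\begin{proof}
Call closed subfields $M,M'\supseteq C$ \emph{transversal} if they are
independent over $C$ and
$$
\td(M/C)=\td(M'/C)=\td(K/MM')=\kappa .
$$
Split a transcendence basis of $K$ over $AB$ into three sets of size $\kappa$,
and adjoin the first to $A$ and the second to $B$. This only shrinks $G_A$ and
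$G_B$, so we may assume that $A$ and $B$ are transversal. By (a) and (b), if
$M'$ and $M''$ are both transversal to $M$, then every $C$-isomorphism
$M'\to M''$ extends to an element of $G_M$.

Let $g\in G_C$. Choose elements $y_\alpha$, $\alpha<\kappa$, so that $y_\alpha$
lies in neither of the fields
$$
\acl(A\cup\{y_\beta:\beta<\alpha\}),\qquad
\acl(gA\cup\{y_\beta:\beta<\alpha\}).
$$
This is possible because $K$ is not a union of two proper subfields. Take
$J\subset\kappa$ with $|J|=|\kappa\setminus J|=\kappa$, and put
$M=\acl(C\cup\{y_\alpha:\alpha\in J\})$. Then $M$ is transversal to $A$ and to
$gA$. Since $B$ and $M$ are both transversal to $A$, an element of $G_A$
conjugates $G_B$ to $G_M$. Since $A$ and $gA$ are both transversal to $M$, some
$h\in G_M$ agrees with $g$ on $A$. Thus
$g\in G_MG_A\subseteq\langle G_A,G_B\rangle$.
\end{proof}

Let $L$ be a closed subfield of codimension $\kappa$. For $S\subseteq K$ we
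abbreviate $\acl(L\cup S)$ to $[S]$. If $Y,Y'$ are subsets of one
transcendence basis of $K$ over $L$, then $[Y]$ and $[Y']$ are independent
over $[Y\cap Y']$, and this field is their intersection.

A nonempty tuple $(\sigma_i)_{i\in I}$ of elements of $G_L$ is
\emph{free over} $L$ if the $\sigma_i$ permute some transcendence basis $Z$ of
$K$ over $L$, and the resulting action on $Z$ of the free group with basis $I$
is free and has $\kappa$ orbits. The \emph{graph} of such an action has one
edge joining $z$ to $\sigma_iz$ for each $z\in Z$ and $i\in I$. An action is
free exactly when its graph is a forest. A nonempty subtuple of a free tuple
is free.

A permutation of $Z$ has many extensions to $K$. The next lemma shows that,
for a free tuple, the choice does not matter up to conjugacy.

\begin{Lem}\label{Conj}
Any two tuples $(\sigma_i)_{i\in I}$ and $(\sigma'_i)_{i\in I}$ that are free
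over $L$ are conjugate by an element of $G_L$.
\end{Lem}

\begin{proof}
Let $Z,Z'$ be the corresponding bases, and let $\varphi:Z\to Z'$ be an
equivariant bijection. For $\sigma=\sigma_i^{\pm1}$ write $\sigma'$ for
$(\sigma'_i)^{\pm1}$. Consider the pairs $(W,f)$ in which $W\subseteq Z$ meets
every orbit in a connected or empty set, $f:[W]\to[\varphi W]$ is an
$L$-isomorphism extending $\varphi|_W$, and
\begin{equation}\label{equiv}
f=\sigma'f\sigma\inv\quad\text{on }[W\cap\sigma W]
\end{equation}
for all $\sigma=\sigma_i^{\pm1}$. The conditions for $\sigma$ and for
$\sigma\inv$ are equivalent. The pair $(\varnothing,\mathrm{id}_L)$ qualifies,
and so does the union of a chain of such pairs. Take a maximal pair $(W,f)$.
It suffices to show that $W=Z$.

Suppose that some orbit misses $W$, and let $z$ belong to it. Extend $f$ to
$[W\cup\{z\}]$ in any way with $fz=\varphi z$. Adding $z$ changes none of the
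sets $W\cap\sigma W$, so this contradicts maximality.

If $W$ meets all orbits and $W\ne Z$, then there is $z=\sigma w\notin W$ with
$w\in W$ and $\sigma=\sigma_i^{\pm1}$. The orbit is a tree, so no other edge
joins $z$ to $W$. Put $V=W\cap\sigma W$. As
$\sigma\inv(V\cup\{z\})\subseteq W$, the map $f_1=\sigma'f\sigma\inv$ is defined
on $[V\cup\{z\}]$. It extends $\varphi$ on $V\cup\{z\}$, and by \eqref{equiv}
it agrees with $f$ on $[V]$. By (a) and (b), the maps $f$ and $f_1$ have a
common extension $[W\cup\{z\}]\to[\varphi W\cup\{\varphi z\}]$. When $z$ is
added to $W$, the set $W\cap\sigma W$ becomes $V\cup\{z\}$, and the sets
attached to the other generators do not change. So \eqref{equiv} persists, and
maximality is contradicted again.
\end{proof}

We come to the main construction.

\begin{Lem}\label{Twist}
Let $X$ be a transcendence basis of $K$ over $L$, and let $g\in G_L$. There
are permutations $\pi_i$, $i<\kappa$, of $X$ with the following property. For
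any $\rho_i\in G_L$ extending $\pi_i$ and any function
$\eps:\kappa\to\{0,1\}$, the tuple
$$
(g^{\eps(i)}\rho_i)_{i<\kappa}
$$
is free over $L$.
\end{Lem}

\begin{proof}
For $Y\subseteq X$ let $Y^+$ denote a subset of $X$ containing $Y$ such that
$$
g[Y]\cup g\inv[Y]\subseteq[Y^+].
$$
We take $Y^+$ finite if $Y$ is finite, and of cardinality $|Y|$ otherwise. For
$s=(i,e)\in\kappa\times\{1,-1\}$ put $\bar s=(i,-e)$, and write $\pi_s$ for
$\pi_i^e$; the same convention applies to other indexed families of maps.
Enumerate $X$ as $(x_\alpha)_{\alpha<\kappa}$, and fix a sequence
$(s_\alpha)_{\alpha<\kappa}$ in which every $s$ occurs $\kappa$ times.

\smallskip
\emph{The permutations.} We build the $\pi_i$ as increasing unions of partial
injections, together with increasing sets $Y_\alpha\subseteq X$. Everything is
empty at the start, and unions are taken at limit stages. Let $D_{\alpha,s}$
be the domain of $\pi_s$ at the beginning of stage $\alpha$. We shall have
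$D_{\alpha,s}\subseteq Y_\alpha$ for all $s$.

At stage $\alpha$ let $s=s_\alpha$, pick $y_\alpha\in X\setminus Y_\alpha$, and
put
$$
A_\alpha=(Y_\alpha\cup\{x_\alpha,y_\alpha\})^+,\qquad B_\alpha=A_\alpha^+ .
$$
Extend $\pi_s$ to $A_\alpha$ by mapping $A_\alpha\setminus D_{\alpha,s}$
injectively into $X\setminus B_\alpha$, and set
$$
Y_{\alpha+1}=(B_\alpha\cup\pi_sA_\alpha)^+ .
$$
These sets are finite for finite $\alpha$ and have size at most $|\alpha|$
otherwise, so the choices can always be made. The earlier values of $\pi_s$
lie in $Y_\alpha\subseteq B_\alpha$. Hence $\pi_s$ remains injective, and
\begin{equation}\label{fresh}
\pi_sA_\alpha\cap B_\alpha=\pi_sD_{\alpha,s}.
\end{equation}
Every $s$ occurs cofinally often, so each $\pi_i$ ends up a permutation of $X$.

\smallskip
\emph{The new basis.} Let $\rho_i$ and $\eps$ be given, and put
$\sigma_i=g^{\eps(i)}\rho_i$. For $s=(i,e)$ we have
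$\sigma_s=u_s\rho_sv_s\inv$, where
$$
(u_s,v_s)=(g^{\eps(i)},1)\ \text{ if }e=1,\qquad
(u_s,v_s)=(1,g^{\eps(i)})\ \text{ if }e=-1 .
$$
Note that $v_{\bar s}=u_s$, and that
\begin{equation}\label{transport}
\sigma_s(v_s[Y])=u_s[\pi_sY]\qquad(Y\subseteq X).
\end{equation}
We construct increasing sets $Z_\alpha\subseteq K$, algebraically independent
over $L$, and increasing subsets $Z_{\alpha,s}\subseteq Z_\alpha$ such that
\begin{equation}\label{invariants}
Z_\alpha\subseteq[Y_\alpha],\qquad
\sigma_sZ_{\alpha,s}=Z_{\alpha,\bar s},\qquad
[Z_{\alpha,s}]=v_s[D_{\alpha,s}]
\end{equation}
for all $s$. Again we start with empty sets and take unions at limit stages.

At stage $\alpha$ let $s=s_\alpha$ and $E=v_s[A_\alpha]$. By the choice of
$A_\alpha$, the field $E$ contains $[Y_\alpha]$, $x_\alpha$ and $y_\alpha$.
Extend $Z_\alpha$ to a transcendence basis $W$ of $E$ over $L$, and call the
elements of $W\setminus Z_\alpha$ \emph{roots}. There is at least one root,
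because $y_\alpha\notin[Y_\alpha]$.

The set $W'=W\setminus Z_{\alpha,s}$ is a transcendence basis of $E$ over
$v_s[D_{\alpha,s}]$. By \eqref{transport}, the set $\sigma_sW'$ is a
transcendence basis of $u_s[\pi_sA_\alpha]$ over $u_s[\pi_sD_{\alpha,s}]$. By
\eqref{fresh}, the fields $u_s[\pi_sA_\alpha]$ and $u_s[B_\alpha]$ are
independent over $u_s[\pi_sD_{\alpha,s}]$. So $\sigma_sW'$ is algebraically
independent over $u_s[B_\alpha]$. This field contains $E$, since
$u_s\inv v_s\in\{1,g,g\inv\}$ and $B_\alpha=A_\alpha^+$. Therefore
$$
Z_{\alpha+1}=W\cup\sigma_sW'
$$
is a disjoint union and is algebraically independent over $L$. Put
$$
Z_{\alpha+1,s}=W,\qquad
Z_{\alpha+1,\bar s}=\sigma_sW=Z_{\alpha,\bar s}\cup\sigma_sW',
$$
and leave the other subsets unchanged. We have $W\subseteq[B_\alpha]$,
$[W]=v_s[A_\alpha]$ and
$[\sigma_sW]=v_{\bar s}[\pi_sA_\alpha]\subseteq[Y_{\alpha+1}]$. Thus
\eqref{invariants} holds for $\alpha+1$.

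\smallskip
\emph{Freeness.} The union $Z$ of the sets $Z_\alpha$ is a transcendence basis
of $K$ over $L$, since $x_\alpha\in[Z_{\alpha+1}]$. For every $s$, each
$z\in Z$ eventually belongs to $Z_{\alpha,s}$. Hence the $\sigma_i$ permute
$Z$, and each edge of the graph of the action arises at some stage $\alpha$ as
the edge from an element $w\in W'$ to the new element $\sigma_{s_\alpha}w$.
Orient it in this direction.

Every vertex receives at most one edge, and that edge comes from a vertex
introduced earlier. A last introduced vertex of a circuit would receive two
edges, so the graph is a forest. Roots receive no edges, so a simple path
between two roots would also contain a vertex receiving two edges. Thus
distinct roots lie in distinct orbits, and there are $\kappa$ orbits.
\end{proof}

By Lemma \ref{Conj}, the $2^\kappa$ tuples in Lemma \ref{Twist} are all
conjugate. Before using this, we record a counterpart of the interpretation of
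rank one summands in \cite{To}. It is not needed for the main theorem.

\begin{Prop}\label{Def}
For a closed subfield $L$ of codimension $\kappa$, the subgroup $G_L$ is
definable in $G$ by an existential formula with two parameters. Consequently,
for each $n<\omega$, the action of $G$ on the ordered set of closed subfields of
dimension at most $n$ is first-order interpretable in $G$ with parameters.
\end{Prop}

\begin{proof}
Fix a pair $(\tau,\tau')$ that is free over $L$, with basis $X$. Every element
of $K$ lies in $[S]$ for a finite $S\subseteq X$, and $S\cap\tau^mS=\varnothing$
for large $m$. Hence the fixed field of $\tau$ is $L$, and the same holds for
$\tau'$. Let $R(\rho,\sigma)$ say that the pair $(\rho,\sigma)$ is conjugate in
$G$ to $(\tau,\tau')$. Then $R(\rho,\sigma)$ implies that $\rho$ and $\sigma$
have the same fixed field. We claim that $g\in G_L$ if and only if
$$
\exists\rho\,\exists\sigma\ \bigl(R(\tau,\rho)\wedge R(\rho,\sigma)\wedge
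R(\rho,g\sigma)\bigr).
$$
If the formula holds, then $\sigma$ and $g\sigma$ fix $L$ pointwise, and so
does $g$.

Conversely, let $g\in G_L$. The permutation $\tau$ of $X$ has $\kappa$ cycles,
all infinite. In the proof of Lemma \ref{Twist}, choose $y_\alpha$ on a cycle
that misses $Y_\alpha$, and choose the new values of $\pi_{s_\alpha}$ on
pairwise distinct cycles that miss $B_\alpha$. In the graph of $(\tau,\pi_0)$
collapse each cycle of $\tau$ to a vertex, and orient each $\pi_0$-edge towards
the newly chosen value. Every vertex receives at most one edge, from a vertex
met earlier, and the cycles of the $y_\alpha$ receive none. As before, the graph
is a forest with $\kappa$ components. Thus $(\tau,\rho_0)$, $(\rho_0,\rho_1)$ and
$(\rho_0,g\rho_1)$ are free over $L$, and all three satisfy $R$ by Lemma
\ref{Conj}.

Finally, the closed subfields of a given finite dimension form one orbit. Their
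stabilizers are therefore the conjugates of one definable subgroup, and
inclusion of subfields is reverse inclusion of stabilizers.
\end{proof}

An isomorphism might a priori move these parameters to elements of quite
another kind. To control isomorphisms we use the index of a subgroup.

\begin{Th}\label{SIP}
Let $H$ be a subgroup of $G$.

{\em (i)} If $[G:H]\le\kappa$, then $H\supseteq G_A$ for some closed subfield
$A$ of dimension less than $\kappa$.

{\em (ii)} If $[G:H]<\kappa$, then $H=G$.
\end{Th}

\begin{proof}
Assume that $[G:H]\le\kappa$, and fix a transcendence basis $T$ of $K$ over $k$.

\begin{Claim}\label{Full}
There is a partition $T=X\sqcup Y$ with $|X|=|Y|=\kappa$ such that, for
$L=\acl(Y)$, every permutation of $X$ extends to an element of $H\cap G_L$.
\end{Claim}

Partition $T$ into sets $X_j$, $j<\kappa$, of size $\kappa$. Let $P$ be the group
of those elements of $G$ that map each $X_j$ onto itself. It maps onto
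$\prod_j\Sym(X_j)$. If the image of $H\cap P$ in every factor were a proper
subgroup, then $H\cap P$ would have index at least $2^\kappa$ in $P$. So
$H\cap P$ maps onto $\Sym(X)$ for some $X=X_j$. Put $Y=T\setminus X$ and
$L=\acl(Y)$.

The subgroup $N=P\cap G_L$ is normal in $P$ and maps onto $\Sym(X)$. Hence the
image of $H\cap N$ is a normal subgroup of $\Sym(X)$ of index at most $\kappa$.
By Baer's theorem \cite{Baer}, every proper normal subgroup of $\Sym(X)$
consists of permutations moving fewer than $\kappa$ points, and so has index
$2^\kappa$. Thus the image is all of $\Sym(X)$, which proves Claim \ref{Full}.

\begin{Claim}\label{Half}
The subgroup $H$ contains $G_L$.
\end{Claim}

Suppose that $g\in G_L\setminus H$. Apply Lemma \ref{Twist} to $X$ and $g$, and
use Claim \ref{Full} to take all $\rho_i$ in $H\cap G_L$. Then
$g^{\eps(i)}\rho_i\in H$ if and only if $\eps(i)=0$. By Lemma \ref{Conj}, for
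each $\eps:\kappa\to\{0,1\}$ there is $f_\eps\in G_L$ with
$$
f_\eps\rho_if_\eps\inv=g^{\eps(i)}\rho_i\qquad(i<\kappa).
$$
The element $f_\eps f_\delta\inv$ conjugates $g^{\delta(i)}\rho_i$ to
$g^{\eps(i)}\rho_i$. If it lies in $H$, then $\eps(i)=\delta(i)$ for every $i$.
So $H$ has $2^\kappa$ cosets, a contradiction. This proves Claim \ref{Half}.

\smallskip
There are subsets $Y_\xi\subseteq Y$, $\xi<\kappa^+$, of size $\kappa$ whose
pairwise intersections have size less than $\kappa$. We recall the argument,
which also works for singular $\kappa$. Identify $Y$ with $\kappa\times\kappa$,
and define the $Y_\xi$ recursively as graphs of functions $\kappa\to\kappa$. If
the earlier functions are listed as $(\psi_\gamma)_{\gamma<\kappa}$, give the
next one a value at $\alpha$ outside $\{\psi_\gamma(\alpha):\gamma\le\alpha\}$.

Choose $g_\xi\in G$ with $g_\xi L=\acl(Y_\xi)$. There are $\xi\ne\eta$ with
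$g_\xi H=g_\eta H$. By Claim \ref{Half}, the subgroup
$g_\xi Hg_\xi\inv=g_\eta Hg_\eta\inv$ contains both $G_{\acl(Y_\xi)}$ and
$G_{\acl(Y_\eta)}$. By Lemma \ref{Gen} it contains
$G_{\acl(Y_\xi\cap Y_\eta)}$. So (i) holds with
$A=g_\xi\inv\acl(Y_\xi\cap Y_\eta)$.

If $[G:H]<\kappa$, the same argument applies to a family of $\kappa$ pairwise
disjoint sets $Y_\xi$. It gives $A=k$, which proves (ii).
\end{proof}

\section{Invariance of the geometry of closed subfields}

We keep the notation of Section 1. Our aim is to show that an isomorphism
matches the stabilizers of finite-dimensional closed subfields. First we
describe the subgroups that contain such a stabilizer.

\begin{Lem}\label{Least}
Suppose that a subgroup $H\le G$ contains $G_B$ for a finite-dimensional closed
subfield $B$, and let $B$ have the least possible dimension. Then $hB=B$ for all
$h\in H$.
\end{Lem}

\begin{proof}
Let $\bar b\in K^n$ be a transcendence basis of $B$ over $k$, and let
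$O=H\bar b$. Choose $\bar c=h_0\bar b\in O$ for which $d=\td(B(\bar c)/B)$ is
maximal. Let $V\subseteq K^n$ be the locus of $\bar c$ over $B$. It is an
irreducible variety of dimension $d$, since $B$ is algebraically closed.

Let $h\in H$. As $hO=O$, every tuple in $O$ has transcendence degree at most $d$
over $hB$. Take a point $\bar c'\in V$ generic over the compositum of $B$ and
$hB$. An element of $G_B$ sends $\bar c$ to $\bar c'$, so $\bar c'\in O$. The
locus of $\bar c'$ over $hB$ is therefore an irreducible variety of dimension at
most $d$. It contains $V$, and hence equals $V$. So $V$ is defined over $hB$.

The ideal of $V$ has a least field of definition. Consequently $V$ is defined
over the closed subfield $C=\bigcap_{h\in H}hB$, and $\td(C(\bar c)/C)=d$. This
means that $B$ and $h_0B=\acl(\bar c)$ are independent over $C$. The group $H$
contains $G_B$ and $G_{h_0B}$, so it contains $G_C$ by Lemma \ref{Gen}. By
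minimality $C=B$. Thus $B\subseteq hB$ for every $h\in H$, and the two fields are
equal because they have the same finite dimension.
\end{proof}

Let $k'\subset K'$ be a second pair of algebraically closed fields, with
$\kappa'=\td(K'/k')$ infinite, and let $G'=\Aut(K'/k')$.

\begin{Th}\label{Lattice}
Assume that $k$ and $k'$ are countable, and let $\theta:G\to G'$ be a group
isomorphism. Then there is an isomorphism $A\mapsto A^\theta$ between the
lattices of finite-dimensional closed subfields of $K$ and of $K'$ such that
$$
\theta(G_A)=G'_{A^\theta}.
$$
\end{Th}

\begin{proof}
The stabilizer of an element of $K\setminus k$ has index $|K|=\kappa$. By Theorem
\ref{SIP}(ii), the cardinal $\kappa$ is therefore the least index of a proper
subgroup of $G$. Hence $\kappa=\kappa'$.

Say that a closed subfield $A\subseteq K$ \emph{supports} an element $a\in K'$ if
$\theta(G_A)$ fixes $a$. By Theorem \ref{SIP}(i), every element of $K'$ has a
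support of dimension less than $\kappa$. Since $G'$ is transitive on
$K'\setminus k'$, the least dimension of a support is the same cardinal
$\lambda$ for all $a\in K'\setminus k'$. Elements of $k'$ are supported by $k$.
Using $\theta\inv$, we define in the same way supports in $K'$ of elements of
$K$, and a cardinal $\lambda'<\kappa$.

\begin{Claim}\label{Finite}
The cardinals $\lambda$ and $\lambda'$ are finite.
\end{Claim}

Otherwise we may assume by symmetry that $\lambda$ is infinite and
$\lambda\ge\lambda'$. Let $a\in K'\setminus k'$, let $A_1$ be a support of $a$ of
dimension $\lambda$, and choose a closed subfield $A\supset A_1$ with
$\td(A/A_1)=\lambda$. Then $|A|=\lambda$. For each element of $A$ choose a
support in $K'$ of dimension at most $\lambda$. These supports generate a closed
subfield $B'\subset K'$ of cardinality at most $\lambda$, and
$G'_{B'}\le\theta(G_A)$. Hence every element fixed by $\theta(G_A)$ lies in $B'$.

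Let $N$ be the setwise stabilizer of $A$ in $G$. The subgroup $G_A$ is normal in
$N$, and $\theta(G_A)$ fixes $a$. So $\theta(G_A)$ fixes the whole orbit
$\theta(N)a$ pointwise, and this orbit lies in $B'$. Thus
$$
N_a=\{h\in N:\theta(h)a=a\}
$$
contains $G_A$ and has index at most $\lambda$ in $N$. Now $N/G_A\cong\Aut(A/k)$,
and we apply Theorem \ref{SIP}(i) to the extension $A/k$, whose transcendence
degree is $\lambda$. It provides a closed subfield $A_0\subset A$ of dimension
less than $\lambda$ with $N\cap G_{A_0}\le N_a$.

The field $A_2=\acl(A_0\cup A_1)$ supports $a$, and
$$
\td(A_2/A_0)=\td(A/A_2)=\lambda .
$$
Interchanging a transcendence basis of $A_2$ over $A_0$ with one of $A$ over
$A_2$, we obtain $h\in N\cap G_{A_0}$ such that $A_2$ and $hA_2$ are independent
over $A_0$. Since $\theta(h)$ fixes $a$, the field $hA_2$ also supports $a$. Both
fields lie in $A$, which has codimension $\kappa$. By Lemma \ref{Gen}, the field
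$A_0$ supports $a$. This contradicts the definition of $\lambda$ and proves Claim
\ref{Finite}.

\begin{Claim}\label{Contains}
For every finite-dimensional closed subfield $A\subset K$ there is a
finite-dimensional closed subfield $B'\subset K'$ with $G'_{B'}\le\theta(G_A)$.
The same holds for $\theta\inv$.
\end{Claim}

Let $x_1,\dots,x_n$ be a transcendence basis of $A$ over $k$. By Claim
\ref{Finite}, some finite-dimensional closed subfield $B'\subset K'$ supports all
the $x_j$. The group $\theta\inv(G'_{B'})$ fixes $k(x_1,\dots,x_n)$ pointwise, so
its orbits on $A$ are finite. By Theorem \ref{SIP}(ii), applied to $K'/B'$, this
group has no proper subgroup of finite index. Hence it fixes $A$ pointwise, and
Claim \ref{Contains} follows.

\begin{Claim}\label{Equal}
If $B'$ in Claim \ref{Contains} has the least possible dimension, then
$\theta(G_A)=G'_{B'}$.
\end{Claim}

By Lemma \ref{Least}, the group $\theta(G_A)$ preserves $B'$, and so normalizes
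$G'_{B'}$. Thus $M=\theta\inv(G'_{B'})$ is a normal subgroup of $G_A$. By Claim
\ref{Contains} for $\theta\inv$, it contains $G_{A_1}$ for a finite-dimensional
closed subfield $A_1$, and necessarily $A_1\supseteq A$. Choose $g\in G_A$ such
that $A_1$ and $gA_1$ are independent over $A$. Then $M$ contains $G_{A_1}$ and
$G_{gA_1}$, so $M=G_A$ by Lemma \ref{Gen}. This proves Claim \ref{Equal}.

\smallskip
Let $A^\theta$ be the field $B'$ of Claim \ref{Equal}; it is the fixed field of
$\theta(G_A)$. The same construction for $\theta\inv$ gives the inverse of the
map $A\mapsto A^\theta$. Both maps preserve inclusion, because
$A\subseteq A_1$ is equivalent to $G_{A_1}\le G_A$.
\end{proof}

\begin{Rem}
Countability of the base fields was used to bound the cardinalities of $K$, $K'$,
$A$ and $B'$ by the relevant transcendence degrees. Theorem \ref{SIP} does not
need it. We make no claim about isomorphisms over uncountable base fields, or
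about extensions of finite transcendence degree.
\end{Rem}

\begin{Th}\label{Main}
Let $K$ and $K'$ be algebraically closed fields of infinite transcendence degree
over countable subfields $F$ and $F'$. For every group isomorphism
$$
\theta:\Aut(K/F)\to\Aut(K'/F')
$$
there is a field isomorphism $\varphi:K\to K'$ such that
$\theta(g)=\varphi g\varphi\inv$ for all $g$. It is unique in characteristic
zero, and unique up to a power of the Frobenius automorphism in positive
characteristic.
\end{Th}

\begin{proof}
The \emph{geometry} of an extension $K/k$ of algebraically closed fields has as
its \emph{points} the closed subfields of dimension one. A point $p$ belongs to
the closure of a set $\mathcal P$ of points if
$p\subseteq\acl(\bigcup\mathcal P)$. We need the following result of Evans and
Hrushovski \cite{EH}; for the formulation with two extensions see Gismatullin
\cite{Gi}.

\begin{theo}
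Let $K/k$ and $K'/k'$ be extensions of algebraically closed fields of
transcendence degree at least $5$. Every isomorphism between their geometries is
induced by a field isomorphism $K\to K'$ taking $k$ onto $k'$. An automorphism of
$K$ that preserves $k$ and maps every point onto itself is the identity in
characteristic zero, and an integral power of the Frobenius automorphism $\Fr$ in
positive characteristic.
\end{theo}

Put $\Gamma=\Aut(K/F)$. Let $k$ be the algebraic closure of $F$ in $K$, and let
$G=\Aut(K/k)$. Define $\Gamma',k',G'$ likewise. The quotient
$\Gamma/G\cong\Aut(k/F)$ is profinite, while $G$ has no proper subgroup of finite
index by Theorem \ref{SIP}(ii). Hence $G$ is the intersection of all subgroups of
finite index in $\Gamma$, and so $\theta(G)=G'$.

The lattice isomorphism of Theorem \ref{Lattice} restricts to an isomorphism of
geometries. So there is a field isomorphism $\varphi:K\to K'$ with
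$\varphi k=k'$ and $\varphi p=p^\theta$ for every point $p$. For $g\in\Gamma$ we
have $gG_pg\inv=G_{gp}$, whence
$$
\theta(g)\,p^\theta=(gp)^\theta=\varphi g\varphi\inv p^\theta .
$$
Thus $\theta(g)\inv\varphi g\varphi\inv$ preserves $k'$ and every point of the
geometry of $K'/k'$. In characteristic zero it is the identity, as required.

In positive characteristic we obtain
$$
\varphi g\varphi\inv=\theta(g)\Fr^{n(g)}
$$
for some $n(g)\in\Z$. The element $\Fr$ is central in $\Aut(K')$ and has infinite
order, so $n:\Gamma\to\Z$ is a homomorphism. It vanishes on $G$, because no
nontrivial power of $\Fr$ fixes $k'$ pointwise. Hence $n$ factors through the
profinite group $\Gamma/G$. Each element of a profinite group lies in a quotient
of
$$
\widehat{\Z}=\Z_2\times\prod_{\ell\ne2}\Z_\ell ,
$$
where $\Z_\ell$ denotes the $\ell$-adic integers. The first factor is
$3$-divisible and the second is $2$-divisible, so every homomorphism
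$\widehat\Z\to\Z$ is zero. Therefore $n=0$.

If $\varphi_1$ and $\varphi_2$ both induce $\theta$, then
$\varphi_1\inv\varphi_2$ centralizes $G$. It preserves $k$ and each point $p$,
these being the fixed fields of $G$ and of $G_p$. The uniqueness assertion now
follows from the quoted theorem.
\end{proof}

\begin{cor}
Let $K$ and $K'$ be algebraically closed fields of infinite transcendence degree
over their prime fields.

{\em (i)} The groups $\Aut(K)$ and $\Aut(K')$ are isomorphic if and only if
$K\cong K'$.

{\em (ii)} Every automorphism of $\Aut(K)$ is inner. The centre of $\Aut(K)$ is
trivial in characteristic zero and is generated by $\Fr$ in positive
characteristic. In particular, the group $\Aut(\C)$ is complete.

{\em (iii)} The automorphism group of $\Aut(\C/\overline\Q)$ is isomorphic to
$\Aut(\C)$, and its outer automorphism group is isomorphic to
$\Gal(\overline\Q/\Q)$.
\end{cor}

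\begin{proof}
For (i) and (ii), apply Theorem \ref{Main} with $F$ and $F'$ the prime fields.
The centre is described by the uniqueness assertion for $\theta=\mathrm{id}$. For
(iii), take $F=F'=\overline\Q$. The group $\Aut(\C)$ acts by conjugation on its
normal subgroup $\Aut(\C/\overline\Q)$, and by Theorem \ref{Main} every
automorphism of this subgroup is induced by exactly one element of $\Aut(\C)$.
The quotient of $\Aut(\C)$ by this subgroup is $\Gal(\overline\Q/\Q)$.
\end{proof}

\end{document}
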